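\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\div{\mathop{\rm div}\nolimits}
\def\de{\,\mathrm{d}}
\def\e{\mathrm{e}}
\def\ep{\varepsilon}
\def\R{\mathbb R}
\def\BB{\mathscr B}
\def\DD{\mathscr D}
\def\LL{\mathscr L}

\begin{document}

\title{Instability of viscoelastic pipe flow at every Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Hagen--Poiseuille flow of an Oldroyd-B fluid in a circular pipe, when the polymer carries a small part of the viscosity. For every Reynolds number, zero included, we show that this flow is linearly and nonlinearly unstable as soon as the relaxation time is large enough.
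\end{abstract}

\maketitle

\section{Introduction}

The Oldroyd-B model of a dilute polymer solution (see \cite{Ol}, \cite{CS}) adds a stress with Maxwell memory to the Navier--Stokes equations:
\begin{equation}\label{mom}
R\big(\partial_tu+(u\cdot\nabla)u\big)-\beta\Delta u+\nabla p=\frac{1-\beta}{W}\div\sigma,\qquad \div u=0,
\end{equation}
\begin{equation*}
\sigma(t)=\int_{-\infty}^t\frac1W\e^{-\frac{t-r}{W}}\mathsf F(t,r)\mathsf F(t,r)^T\de r.
\end{equation*}
Here $u$ is the velocity, $p$ is the pressure, and $\mathsf F(t,r)$ is the gradient of the deformation from time $r$ to time $t$. The parameters are the Reynolds number $R\ge0$, the relaxation time (or Weissenberg number) $W>0$, and the fraction $\beta\in(0,1)$ of the viscosity due to the solvent. We use the constitutive law in its differential form
\begin{equation}\label{const}
\partial_t\sigma+(u\cdot\nabla)\sigma-(\nabla u)\sigma-\sigma(\nabla u)^T+\frac1W(\sigma-I)=0.
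\end{equation}
The fluid fills the pipe $\{(y,z)\in\R^2\times\R:|y|<1\}$, and $u=0$ on the wall.

Our subject is the stability of the Hagen--Poiseuille flow, whose velocity is $(1-|y|^2)e_3$. For a Newtonian fluid this flow is expected to be linearly stable for every $R$; a proof for large $R$ is in \cite{CWZ}. The same was long expected for \eqref{mom}--\eqref{const}, and at small $R$ the transition has accordingly been attributed to perturbations of finite amplitude (see \cite{MS}).

Garg, Chaudhary, Khalid, Shankar, and Subramanian \cite{Ga} discovered numerically an unstable axisymmetric mode, which travels almost at the speed of the axis. In the computations of \cite{Ch} this mode is not found below $R\approx63$. By contrast, its analogue in a plane channel has been followed numerically down to $R=0$ when $\beta$ is close to $1$ (see \cite{KSS} and the survey \cite{CS}). The asymptotic studies \cite{DZ} and \cite{KP} lead to reduced eigenvalue problems, which are again solved numerically. To our knowledge, two questions have remained open: to prove the instability of pipe flow for some value of the parameters, and to decide whether it can occur without inertia.

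We answer both. We prove (Theorems \ref{thm-lin} and \ref{thm-nonlin}) that there are absolute constants $\beta_0<1$ and $K$ such that the flow is linearly and nonlinearly unstable whenever
\begin{equation}\label{cond}
R\ge0,\qquad\beta_0<\beta<1,\qquad (1-\beta)W\ge K(1+R)^{1/3}.
\end{equation}
In particular, there is no positive Reynolds number below which pipe flow is always stable. For large $R$ the last inequality has the form $R\ge C((1-\beta)W/R)^{-3/2}$, which is the scaling of the threshold observed in \cite{Ga} and \cite{Ch}.

Our uniform estimates are in the spirit of the work of Dal Maso and Sapio \cite{DMS} on the quasistatic limit for solids with Maxwell memory. After a rescaling, they use the Laplace Transform to turn the memory into a rational coefficient of an elliptic problem. They test this problem with its own solution, and obtain a scalar relation among a few nonnegative quantities. This relation gives a bound that is uniform in the small parameter, and so they can pass to the limit for each value of the Laplace variable. Our two main estimates (Lemmas \ref{lem-gard} and \ref{lem-key}) are of this kind. The difference is that in \cite{DMS} the roots of the relevant scalar function lie in the left half-plane, while here the shear produces one in the right half-plane. The steps of the proof are described after Theorem \ref{thm-nonlin}.

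\section{Hypotheses and statement of the problem}

Let $\Omega$ be the unit disc of $\R^2$. We write $(\nabla u)_{ij}:=\partial_ju_i$. Dots and colons denote bilinear products, also for complex vectors and matrices, and $\|\cdot\|$ is the $L^2$ norm. We split vectors of $\mathbb C^3$ as $u=(u_\perp,u_3)$, and symmetric matrices into blocks $\tau_{\perp\perp}$, $\tau_{\perp3}$, $\tau_{33}$.

Let $U(y):=1-|y|^2$ and $g(y):=\nabla U(y)=-2y$. The Hagen--Poiseuille flow is the stationary solution of \eqref{mom}--\eqref{const} given by
\begin{equation*}
u_*=Ue_3,\qquad p_*=-4z,\qquad\sigma_*=\begin{pmatrix}I&Wg\\ Wg^T&1+2W^2|g|^2\end{pmatrix}.
\end{equation*}
The linearized system for a perturbation $(u,p,\tau)$, with $\div u=0$ and with $u=0$ on the wall, is
\begin{equation}\label{lin}
\begin{cases}
R\big(\partial_tu+U\partial_zu+(g\cdot u_\perp)e_3\big)-\beta\Delta u+\nabla p=\frac{1-\beta}W\div\tau,\\[2pt]
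\partial_t\tau+U\partial_z\tau+\frac1W\tau=(\nabla u_*)\tau+\tau(\nabla u_*)^T+(\nabla u)\sigma_*+\sigma_*(\nabla u)^T-(u\cdot\nabla)\sigma_*.
\end{cases}
\end{equation}
The Laplace Transform in $t$ and the Fourier Transform in $z$ replace $\partial_t$ by $\lambda$ and $\partial_z$ by $ik$. Setting $G:=\lambda+ikU+\frac1W$, we obtain the following equations in $\Omega$, where all derivatives are taken with respect to $y$:
\begin{equation}\label{stress}
\begin{cases}
G\tau_{\perp\perp}=\nabla u_\perp+\nabla u_\perp^T+ikW(u_\perp\otimes g+g\otimes u_\perp),\\
G\tau_{\perp3}=\tau_{\perp\perp}g+\nabla u_3+W\big((\nabla u_\perp)g+iku_3g+2u_\perp\big)+ik(1+2W^2|g|^2)u_\perp,\\
G\tau_{33}=2g\cdot\tau_{\perp3}+2Wg\cdot\nabla u_3+2ik(1+2W^2|g|^2)u_3+8W^2g\cdot u_\perp,
\end{cases}
\end{equation}
\begin{equation}\label{vel}
\begin{cases}
R(\lambda+ikU)u_\perp-\beta(\Delta-k^2)u_\perp+\nabla p=\frac{1-\beta}W(\div\tau_{\perp\perp}+ik\tau_{\perp3}),\\[2pt]
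R\big((\lambda+ikU)u_3+g\cdot u_\perp\big)-\beta(\Delta-k^2)u_3+ikp=\frac{1-\beta}W(\div\tau_{\perp3}+ik\tau_{33}),
\end{cases}
\end{equation}
\begin{equation}\label{bc}
\div u_\perp+iku_3=0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega.
\end{equation}

\begin{definition}
Let $k\in\R$ and $\Re\lambda>0$. A \emph{growing mode} with parameters $(k,\lambda)$ is a solution $(u,p,\tau)$ of \eqref{stress}--\eqref{bc}, of class $C^\infty(\overline\Omega)$, with $(u,\tau)\ne0$.
\end{definition}

Multiplied by $\e^{\lambda t+ikz}$, a growing mode gives an exponentially growing solution of \eqref{lin}. The next proposition follows from standard elliptic theory, and is proved in the Appendix.

\begin{proposition}\label{prop-fred}
Let $k\in\R$ and $\Re\lambda>0$. Consider \eqref{stress}--\eqref{bc} with sources of class $C^\infty(\overline\Omega)$ added to \eqref{stress} and \eqref{vel}.
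\begin{itemize}
\item[(a)] Every solution with $u\in H^1_0$ and $p,\tau\in L^2$ is of class $C^\infty(\overline\Omega)$.
\item[(b)] If there is no growing mode with parameters $(k,\lambda)$, then a solution exists and $(u,\tau)$ is unique.
\item[(c)] Every growing mode satisfies $\tau\neq0$.
\end{itemize}
\end{proposition}

For the nonlinear problem we fix $k>0$ and work in the periodic pipe $\Pi_k:=\Omega\times(\R/\frac{2\pi}k\mathbb Z)$.

\begin{definition}
A \emph{strong solution} on $[0,T]$ is a solution $(u,p,\sigma)$ of \eqref{mom}--\eqref{const} such that
\begin{gather*}
u\in L^2(0,T;H^2(\Pi_k)\cap H^1_0(\Pi_k)),\qquad Ru\in H^1(0,T;L^2(\Pi_k)),\\
p-p_*\in L^2(0,T;H^1(\Pi_k)),\qquad\sigma\in (H^1\cap L^\infty)((0,T)\times\Pi_k).
\end{gather*}
When $R=0$, an initial condition is imposed only on $\sigma$.
\end{definition}

\section{Statement of the main results}

We set $\Theta:=(1-\beta)W$.

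\begin{theorem}\label{thm-lin}
There are absolute constants $\beta_0\in(0,1)$ and $K,L,c_0>0$ with the following property. If \eqref{cond} holds, then there is an axisymmetric growing mode whose parameters satisfy
\begin{equation}\label{klambda}
k=\frac{\beta L}{2\Theta}\max\Big\{1,\frac R{8\Theta}\Big\},\qquad \frac{c_0}{\Theta}\le\Re\lambda\le|\lambda+ik|\le\frac{12c_0}\Theta.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm-nonlin}
Assume \eqref{cond}, and let $k$ be as in \eqref{klambda}. There are positive constants $\eta$, $\alpha$, and $C_m$ $(m\in\mathbb N)$ with the following property. For every $T>0$ there is a smooth datum $(u^0,\sigma^0)$ on $\overline\Pi_k$, with $\div u^0=0$, $u^0=0$ on the wall, and $\sigma^0$ symmetric and positive definite, such that
\begin{equation*}
\|u^0-u_*\|_{C^m}+\|\sigma^0-\sigma_*\|_{C^m}\le C_m\e^{-\alpha T}\quad\text{for every }m,
\end{equation*}
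and no strong solution on $[0,T]$ with this datum satisfies $|\sigma-\sigma_*|\le\eta$ a.e.\ in $(0,T)\times\Pi_k$.
\end{theorem}

\begin{remark}
The proof uses compactness, and gives no numerical values for $\beta_0$ and $K$. We do not claim that \eqref{cond} is necessary for instability.
\end{remark}

The proof has four steps. In Section \ref{sec-lap} we rescale \eqref{stress}--\eqref{bc} and write it as an elliptic problem for one scalar function. We show that it is close to a simpler limit problem, and that it satisfies a uniform G\aa rding inequality (Lemmas \ref{lem-dec} and \ref{lem-gard}). The limit combines the long-wave scaling of \cite{Ch} and \cite{DZ} with the ultra-dilute limit of \cite{KSS} and \cite{KP}. The polymer then acts only through a tension along the streamlines, as in \cite{RH}.

Section \ref{sec-lim} is the core of the paper. There we solve the limit problem with a given pressure gradient, and we call $\DD(s)$ the integral of the axial displacement over the cross-section, where $s$ is the rescaled Laplace variable. By incompressibility, the eigenvalues are the zeros of $\DD$. The tension is proportional to $|y|^2$, so away from the axis the displacement behaves like $|y|^{-2}$, and its integral is a large logarithm $J$. A thin region around the axis gives a contribution of the opposite sign. We prove (Lemma \ref{lem-asym}) that, to leading order,
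\begin{equation*}
\DD(s)\approx J-\frac1{s\log(1/|s|)},
\end{equation*}
and we deduce that $\DD$ has a zero with $\Re s>0$ (Proposition \ref{prop-root}).

In Section \ref{sec-lin} we show that this eigenvalue persists for the full problem, which proves Theorem \ref{thm-lin}. In Section \ref{sec-nl} we deduce Theorem \ref{thm-nonlin} by the method of Grenier \cite{Gr}.

\section{Use of the Laplace Transform}\label{sec-lap}

\subsection{The rescaled equations}
Given $k>0$, we define $\delta$, $M$, $N$, $\kappa$, and $s$ by
\begin{equation}\label{par}
\delta:=\frac{2(1-\beta)}\beta,\quad M:=\delta kW,\quad N:=\frac{8\Theta}RM,\quad\kappa:=\frac k{\sqrt M},\quad\lambda=-ik+\frac{s-\delta}{\delta W}.
\end{equation}
If $R=0$ we set $N=\infty$ and $1/N=0$. We take $\sqrt M\,y$ as the new space variable and call it $y$ again, so that $\Omega$ becomes the disc $\Omega_M$ of radius $\sqrt M$. In the new variable we put
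\begin{equation*}
x:=|y|^2,\qquad g:=-2y,\qquad S:=s-ix.
\end{equation*}
Then $G=\kappa S/\sqrt M$. We introduce new unknowns by
\begin{equation*}
u_\perp=\kappa v,\quad u_3=w,\quad p=\frac{\beta\sqrt M}\kappa q,\quad \tau_{\perp\perp}=\frac{2M}{\delta^2}P,\quad\tau_{\perp3}=\frac{2M}{\delta^2\kappa}b,\quad\tau_{33}=\frac{2M}{\delta^2\kappa^2}n.
\end{equation*}
Since $W=\sqrt M/(\delta\kappa)$, equations \eqref{stress}--\eqref{bc} become
\begin{equation}\label{stress2}
\begin{cases}
SP=\frac{\delta^2}2(\nabla v+\nabla v^T)+\frac{i\delta}2(v\otimes g+g\otimes v),\\[2pt]
Sb=i|g|^2v+Pg+\frac\delta2\big((\nabla v)g+iwg+2v\big)+\frac{\delta^2}2(\nabla w+i\kappa^2v),\\[2pt]
Sn=2g\cdot b+2i|g|^2w+4g\cdot v+\delta g\cdot\nabla w+i\delta^2\kappa^2w,
\end{cases}
\end{equation}
\begin{equation}\label{vel2}
\begin{cases}
\kappa^2\big[\frac4N(S-\delta)v-\Delta v+\kappa^2v-\div P-ib\big]+\nabla q=0,\\[2pt]
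\frac4N\big((S-\delta)w+g\cdot v\big)-\Delta w+\kappa^2w-\div b-in+iq=0,\\[2pt]
\div v+iw=0\ \text{ in }\Omega_M,\qquad (v,w)=0\ \text{ on }\partial\Omega_M.
\end{cases}
\end{equation}

\subsection{The axisymmetric problem}
Let $V_\infty$ be the Hilbert space of complex functions $\xi\in H^2_{loc}(0,\infty)$ such that
\begin{equation*}
\|\xi\|_V^2:=\int_0^\infty\big(x(1+x)|\xi''|^2+(1+x)^2|\xi'|^2\big)\de x<\infty,\qquad\xi(0)=\xi(\infty)=0.
\end{equation*}
The end values make sense because $\xi'\in L^1(0,\infty)$. Hardy's inequalities give
\begin{equation}\label{hardy}
\int_0^\infty(1+x^{-2})|\xi|^2\de x\le4\|\xi\|_V^2.
\end{equation}
For $M<\infty$ let $V_M$ be the subspace of functions that vanish on $[M,\infty)$. We also use the weaker norm
\begin{equation*}
[\xi]^2:=\int_0^\infty(1+x)|\xi'|^2\de x.
\end{equation*}

\begin{remark}\label{rem-V}
Weakly convergent sequences of $V_\infty$ converge in the norm $[\,\cdot\,]$. Indeed, their tails are uniformly small, and the functions $y\mapsto\xi'(|y|^2)$ are bounded in $H^1(\R^2)$, so the Rellich Theorem applies. Moreover, the functions of $V_M$ with compact support in $[0,M)$ are dense in $V_M$. This follows by dilation if $M<\infty$, and by a cut-off and \eqref{hardy} if $M=\infty$.
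\end{remark}

Let $M<\infty$. To $\phi\in V_M$ we associate the fields
\begin{equation*}
v_\phi(y):=-\frac{i\phi(x)}{2x}\,y,\qquad w_\phi(y):=\phi'(x).
\end{equation*}
They satisfy $\div v_\phi+iw_\phi=0$, and they belong to $H^1_0(\Omega_M)$, since
\begin{equation}\label{point}
|v_\phi|=\frac{|\phi|}{2\sqrt x},\qquad|\nabla v_\phi|\le C\Big(|\phi'|+\frac{|\phi|}x\Big),\qquad|\nabla w_\phi|=2\sqrt x\,|\phi''|.
\end{equation}
Given $\Re s>0$ and $\xi\in V_M$, we set $(v,w):=(v_{S\xi},w_{S\xi})$, we define $P$, $b$, $n$ by \eqref{stress2}, and we put
\begin{equation}\label{form}
\begin{aligned}
4\pi\BB_s(\xi,\phi):={}&\int_{\Omega_M}\Big\{(\nabla w+b)\cdot\nabla\overline{w_\phi}+\Big[\frac4N\big((S-\delta)w+g\cdot v\big)+\kappa^2w-in\Big]\overline{w_\phi}\Big\}\de y\\
&+\kappa^2\int_{\Omega_M}\Big\{(\nabla v+P):\nabla\overline{v_\phi}+\Big[\frac4N(S-\delta)v+\kappa^2v-ib\Big]\cdot\overline{v_\phi}\Big\}\de y.
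\end{aligned}
\end{equation}
We identify $\BB_s$ with an operator from $V_M$ to its antidual. It depends holomorphically on $s$.

\begin{lemma}\label{lem-mode}
If $\Re s>\delta$ and $\BB_s$ is not injective, then there is an axisymmetric growing mode with parameters $(k,\lambda)$.
\end{lemma}

\begin{proof}
Let $\xi\ne0$ belong to the kernel. Replacing $(v_\phi,w_\phi)$ in \eqref{form} by an arbitrary $\varphi\in H^1_0(\Omega_M;\mathbb C^3)$, we obtain a functional $\Lambda(\varphi)$, which is invariant under rotations and reflections of the disc. If $\div\varphi_\perp+i\varphi_3=0$, then the average of $\varphi$ over these symmetries has the form $(v_\phi,w_\phi)$ with $\phi\in V_M$. Hence $\Lambda(\varphi)=0$.

The map $\varphi\mapsto\div\varphi_\perp+i\varphi_3$ is onto $L^2(\Omega_M)$. Therefore there is $q\in L^2(\Omega_M)$ such that \eqref{vel2} holds. The conclusion follows from Proposition \ref{prop-fred}(a).
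\end{proof}

\subsection{Uniform estimates}
For a large number $L$ we define
\begin{equation*}
s_L:=\frac1{\log L\,\log\log L}\le\frac14,\qquad\Sigma:=\Big\{s\in\mathbb C:|s-s_L|\le\frac{s_L}3\Big\}.
\end{equation*}
A pair $(M,N)\in[L,\infty]^2$ is called \emph{admissible} if $\min\{M,N\}=L$. The limit problem is given by the form
\begin{equation*}
\BB^0_s(\xi,\phi):=\int_0^\infty\Big\{x(S\xi)''\,\overline{\phi''}+\Big(x+\frac{S^2}N\Big)\xi'\,\overline{\phi'}\Big\}\de x,
\end{equation*}
which is bounded on $V_\infty$. We also set
\begin{equation*}
\mu:=\frac{\kappa^2}{4N},\qquad\|\xi\|_\mu^2:=\|\xi\|_V^2+\mu\int_0^\infty x|\xi|^2\de x.
\end{equation*}

In the next two lemmas $(M,N)$ is admissible, $M<\infty$, $s\in\Sigma$, and $\delta,\kappa\le1$. The constants depend only on $L$.

\begin{lemma}\label{lem-dec}
For every $\xi,\phi\in V_M$ we have
\begin{equation*}
\Big|\BB_s(\xi,\phi)-\BB_s^0(\xi,\phi)+\mu\int_0^\infty x\,\xi\overline\phi\de x\Big|\le C(\delta+\kappa^2)\|\xi\|_V\|\phi\|_V.
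\end{equation*}
\end{lemma}

\begin{proof}
We may assume $\|\xi\|_V=\|\phi\|_V=1$. Let $m:=(1+x)^{1/2}$, so that $cm^2\le|S|\le m^2$ and $|g|\le2m$. By \eqref{hardy} and \eqref{point},
\begin{equation}\label{bounds}
\|v/m\|+\|\nabla v\|+\|w\|+\|\nabla w/m\|\le C,\qquad\|mv_\phi\|+\|\nabla v_\phi\|+\|w_\phi\|+\|\nabla w_\phi\|\le C.
\end{equation}
Define $b_0$ and $n_0$ by $Sb_0=i|g|^2v$ and $Sn_0=2g\cdot b_0+2i|g|^2w+4g\cdot v$. Using the three equations of \eqref{stress2} in order, we get
\begin{equation}\label{bounds2}
\|P\|+\|b-b_0\|+\|n-n_0\|\le C\delta,\qquad\|b/m\|\le C.
\end{equation}
By \eqref{bounds} and \eqref{bounds2}, up to an error $C(\delta+\kappa^2)$ the right-hand side of \eqref{form} equals
\begin{equation}\label{main-part}
\int_{\Omega_M}\Big\{\nabla w\cdot\nabla\overline{w_\phi}+\Big[\frac4N(Sw+g\cdot v)-\div b_0-in_0\Big]\overline{w_\phi}+\frac{4\kappa^2}NSv\cdot\overline{v_\phi}\Big\}\de y.
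\end{equation}
We have $Sw+g\cdot v=S^2\xi'$. Since $\nabla S=ig$, $\nabla|g|^2=-4g$, and $\div v=-iw$, we also have
\begin{equation*}
-\div b_0-in_0=\frac{|g|^2}{S^2}(Sw+g\cdot v)=4x\xi'.
\end{equation*}
For radial integrands $\mathrm dy=\pi\de x$. Hence \eqref{main-part} equals
\begin{equation*}
4\pi\BB^0_s(\xi,\phi)+4\pi\mu\int_0^\infty\frac{S^2}x\,\xi\overline\phi\de x.
\end{equation*}
As $|S^2/x+x|\le2+1/x$, the conclusion follows from \eqref{hardy}.
\end{proof}

\begin{lemma}\label{lem-gard}
If $\delta$ and $\kappa$ are smaller than a constant depending only on $L$, then $\BB_s$ is a Fredholm operator of index zero, and
\begin{equation}\label{gard}
\|\xi\|_\mu\le C\big(\|\BB_s\xi\|_\mu^*+[\xi]\big)\quad\text{for every }\xi\in V_M,
\end{equation}
where $\|\cdot\|_\mu^*$ is the dual norm of $\|\cdot\|_\mu$ on $V_M$.
\end{lemma}

\begin{proof}
Fix a smooth function $\vartheta$ with values in $[0,\frac{3\pi}4]$, equal to $0$ on $[0,1]$ and to $\frac{3\pi}4$ on $[2,\infty)$. Multiplication by $\e^{-i\vartheta}$ is an isomorphism of $V_M$, uniformly bounded in the norm $\|\cdot\|_\mu$. We have $\Re S\ge\frac23s_L$ everywhere, and $-\frac\pi2<\arg S<-\frac\pi3$ for $x\ge1$. Hence $\Re(\e^{i\vartheta}S)\ge c(1+x)$.

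We apply Lemma \ref{lem-dec} with $\phi=\e^{-i\vartheta}\xi$. Note that $(S\xi)''=S\xi''-2i\xi'$, that $x+S^2/N=-x^2/N+O(1+x)$, and that $|\xi|\le C[\xi]$ on $[0,2]$. We obtain
\begin{align*}
\Re\BB_s(\xi,\e^{-i\vartheta}\xi)\ge{}& c\int_0^\infty x(1+x)|\xi''|^2\de x+\frac1{\sqrt2}\int_0^\infty\Big(\frac{x^2}N|\xi'|^2+\mu x|\xi|^2\Big)\de x\\
&-C\|\xi\|_V[\xi]-C(\delta+\kappa^2)\|\xi\|_V^2.
\end{align*}
Either $N=L$, or $M=L$; in the second case $\int x^2|\xi'|^2\de x\le L[\xi]^2$. In both cases, for small $\delta$ and $\kappa$ the right-hand side is at least $c\|\xi\|_\mu^2-C[\xi]^2$. This gives \eqref{gard}. The Fredholm property follows from the Lax--Milgram Lemma and Remark \ref{rem-V}.
\end{proof}

\section{The limit problem}\label{sec-lim}

This section is devoted to the following result, in which $M=\infty$ is allowed.

\begin{proposition}\label{prop-root}
If $L$ is large enough, then for every admissible pair $(M,N)$ the operator defined by $\BB^0_s$ on $V_M$ is injective for all $s\in\partial\Sigma$, and is not injective for some $s_0$ in the interior of $\Sigma$.
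\end{proposition}

Throughout the section $L$ is large, $(M,N)$ is admissible, and $|s-s_L|<s_L/2$. All constants are now \emph{absolute}: they do not depend on $L$, $M$, $N$, or $s$. Integrals without limits are taken over $(0,M)$. We set
\begin{equation*}
a:=is,\qquad\ep:=|s|,\qquad\ell:=\log\frac1\ep,\qquad d:=L^{2/3},\qquad x_\ep:=\max\{x,\ep\}.
\end{equation*}
Since $S=-i(x+a)$, the substitution $f=(x+a)^2\xi'$ gives
\begin{equation}\label{subst}
i\Big[-\big(x(S\xi)''\big)'+\Big(x+\frac{S^2}N\Big)\xi'\Big]=\LL f:=-\Big(\frac x{x+a}f'\Big)'+iQf,\qquad Q:=\frac x{(x+a)^2}-\frac1N.
\end{equation}

\subsection{A uniform estimate}
We define
\begin{equation*}
Q_0:=\frac1{x_\ep}-\frac1N,\qquad\omega:=|Q_0|+d^{-2},\qquad\|F\|_E^2:=\int\big(|F'|^2+\omega|F|^2\big),\qquad\|h\|_*^2:=\int\frac{|h|^2}\omega.
\end{equation*}
Let $E$ be the space of all $F\in H^1(0,M)$, with $F(M)=0$ if $M<\infty$. Since $\frac\pi3<\arg a<\frac{2\pi}3$, we have
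\begin{equation}\label{coef}
\frac{x_\ep}2\le|x+a|\le2x_\ep,\qquad\Big|\frac x{x+a}-1\Big|\le\frac{2\ep}{x_\ep},\qquad|Q-Q_0|\le\frac{C\ep}{x_\ep^2}.
\end{equation}
The weight $\omega$ satisfies
\begin{equation}\label{om}
\frac1{2x_\ep}\le\omega\le\frac2{x_\ep}\ \text{ on }(0,L/2),\qquad\omega\ge cx^{-4/3}\ \text{ on }(1,\infty).
\end{equation}
Moreover,
\begin{equation}\label{away}
|Q_0(x)|\ge cd^{-2}\quad\text{if }x<M\text{ and }|x-N|\ge d.
\end{equation}
Indeed, if $N\ge2L$, then $M=L$ and $Q_0\ge1/(2L)$. If $N<2L$, then $|Q_0|\ge d/(N(N+d))$, and $L^2=d^3$.

We shall use the multiplier $\chi(x):=\max\{-1,\min\{1,(N-x)/d\}\}$, with $\chi=1$ if $N=\infty$. It has the sign of $Q_0$. Multipliers of this type are standard in resolvent estimates for shear flows.

\begin{lemma}\label{lem-elem}
Given $F\in E$, let $A:=\int|F'|^2$ and $B:=\int\chi Q_0|F|^2$. Then
\begin{equation}\label{AB}
\|F\|_E^2\le C(A+B),
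\end{equation}
\begin{equation}\label{core}
|F(0)|^2+\int\frac\ep{x_\ep^2}|F|^2\le\frac C\ell\|F\|_E^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $I:=(N-d,N+d)\cap(0,M)$. Outside $I$ we have $\omega\le C\chi Q_0$, by \eqref{away}. If $I\ne\emptyset$, then $N<2L$, $\omega\le Cd^{-2}$ on $I$, and
\begin{equation*}
\int_I|F|^2\le C\int_{N-2d}^{N-d}|F|^2+Cd^2A\le Cd^2(A+B).
\end{equation*}
This proves \eqref{AB}. Since $|F(x)-F(0)|^2\le xA$, we have
\begin{equation*}
\ell|F(0)|^2\le2\int_\ep^1\frac{|F|^2}x+2A,\qquad\int_0^1\frac\ep{x_\ep^2}|F|^2\le4|F(0)|^2+2\ep(1+\ell)A.
\end{equation*}
By \eqref{om} we also have $\int_1^M\ep x^{-2}|F|^2\le C\ep\|F\|_E^2$, and \eqref{core} follows.
\end{proof}

\begin{remark}\label{rem-axis}
Suppose that $\LL f=h$ in the sense of distributions, with $f,h\in L^2(0,1)$ and $\int_0^1x|f'|^2<\infty$. Then
\begin{equation}\label{volt}
f'(x)=\frac{x+a}x\int_0^x(iQf-h),
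\end{equation}
because a nonzero constant of integration would give $\int_0^1x|f'|^2=\infty$. In particular $xf'(x)\to0$ as $x\to0^+$, and $f'\in L^2(0,1)$ by Hardy's inequality.
\end{remark}

The next lemma is the counterpart of the uniform elliptic estimate of \cite{DMS}. It includes weights of Agmon type.

\begin{lemma}\label{lem-key}
There is an absolute constant $x_0\ge1$ with the following property. Let $\theta>0$ be locally Lipschitz, with $\theta=1$ on $[0,x_0]$ and $x|\theta'|\le2\theta$. If $\LL f=h$, $\theta f\in E$, and $\|\theta h\|_*<\infty$, then
\begin{equation}\label{key}
\|\theta f\|_E^2\le C\int\theta^2|h||f|+C\sqrt\ep\,\|\theta h\|_*^2.
\end{equation}
In particular, $\|\theta f\|_E\le C\|\theta h\|_*$.
\end{lemma}

\begin{proof}
Let $F:=\theta f$, let $A$ and $B$ be as in Lemma \ref{lem-elem}, and let
\begin{equation*}
Z:=\int\theta^2|h||f|+\sqrt\ep\,\|\theta h\|_*^2+\big(x_0^{-1/3}+\ell^{-1}\big)\|F\|_E^2.
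\end{equation*}
The constants below do not depend on $x_0$. By \eqref{volt}, Hardy's inequality, \eqref{coef}, and \eqref{om},
\begin{equation*}
\int_0^{\sqrt\ep}\frac\ep{x_\ep}|F'|^2\le C\ep^{3/2}\int_0^1|iQf-h|^2\le C\sqrt\ep\,\big(\|F\|_E^2+\|\theta h\|_*^2\big).
\end{equation*}
For $x\ge\sqrt\ep$ we have $\ep/x_\ep\le\sqrt\ep\le\ell^{-1}$. Together with \eqref{core}, this gives
\begin{equation}\label{err}
\int\frac\ep{x_\ep}|F'|^2+\int\frac\ep{x_\ep^2}|F|^2\le CZ.
\end{equation}

Let $\psi$ be either $1$ or $\chi$. We test the equation with $\psi\theta^2\overline f$. There is no boundary term at $0$, by Remark \ref{rem-axis}. If $M=\infty$ there is none at infinity, since $\theta^2f'\overline f$ is integrable. Setting $\gamma:=\theta'/\theta$, we get
\begin{equation*}
\int\frac x{x+a}(F'-\gamma F)\big(\psi\overline{F'}+\psi\gamma\overline F+\psi'\overline F\big)+i\int\psi Q|F|^2=\int\psi\theta^2h\overline f.
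\end{equation*}
By \eqref{om} we have $|\gamma|\le Cx_0^{-1/3}\sqrt\omega$. Therefore \eqref{coef} and \eqref{err} yield
\begin{equation}\label{scalar}
\Big|\int\psi|F'|^2+i\int\psi Q_0|F|^2\Big|\le CZ+C\int|\psi'||F'||F|.
\end{equation}
For $\psi=1$, the real part in \eqref{scalar} gives $A\le CZ$. For $\psi=\chi$, since $|\chi'|\le d^{-1}\le\sqrt\omega$, the imaginary part gives $B\le CZ+C\sqrt A\,\|F\|_E$. By \eqref{AB} and Young's inequality we conclude that $\|F\|_E^2\le CZ$. If $x_0$ and $L$ are large, the last term of $Z$ can be absorbed.
\end{proof}

\begin{remark}\label{rem-ex}
For every continuous $h$ with $\|h\|_*<\infty$ there is a unique $f\in E$ such that $\LL f=h$. Uniqueness follows from Lemma \ref{lem-key}.

If $M<\infty$, the Volterra equation \eqref{volt} can be solved by iteration for every value of $f(0)$. By uniqueness, the solution with $h=0$ and $f(0)=1$ does not vanish at $M$, so we can choose $f(0)$ in such a way that $f(M)=0$. If $M=\infty$, then $f$ is the weak limit of the solutions on the intervals $(0,j)$, which are uniformly bounded by Lemma \ref{lem-key}.

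Suppose that $h$ is holomorphic in $s$, with $\|h\|_*$ locally bounded. Then $\int f/(x+a)^2$ is holomorphic in $s$. For $M<\infty$ this follows from the construction, and for $M=\infty$ from the Vitali Theorem.
\end{remark}

\subsection{The solution with constant pressure gradient}
We now solve $\LL f=i$. Let $\varrho:=a/(x+a)^2$. The construction rests on the identity
\begin{equation}\label{ident}
\LL(x+2a)=i\Big(1-\frac xN\Big)-(1-s)\varrho-\frac{2ia}N,
\end{equation}
which follows from $x(x+2a)=(x+a)^2-a^2$ and $ia=-s$.

By \eqref{coef} and \eqref{om} we have $\|\varrho\|_*\le C$. Let $f_1\in E$ be the solution of $\LL f_1=\varrho$.

\begin{lemma}\label{lem-f1}
We have $\displaystyle\int\varrho f_1=\frac{1+O(\ell^{-1/2})}{i\ell}$.
\end{lemma}

\begin{proof}
Since $|\varrho|\le4\ep/x_\ep^2$, inequality \eqref{core} gives $\int|\varrho||f_1|\le C\ell^{-1/2}\|f_1\|_E$. By \eqref{key}, and by \eqref{core} again,
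\begin{equation}\label{f1}
\|f_1\|_E\le C\ell^{-1/2},\qquad|f_1(0)|\le C\ell^{-1},\qquad|f_1(x)-f_1(0)|\le C\ell^{-1/2}\sqrt x.
\end{equation}
Testing the equation with $(1-x)_+$, we get
\begin{equation*}
\int_0^1(1-x)\varrho=-\int_0^1\frac x{x+a}f_1'+i\int_0^1(1-x)Qf_1.
\end{equation*}
The left-hand side is $1+O(\ep\ell)$. By \eqref{coef} we have $\int_0^1(1-x)Q=\ell+O(1)$ and $\int_0^1\sqrt x\,|Q|\le C$. Hence \eqref{f1} gives
\begin{equation*}
i\ell f_1(0)=1+O(\ell^{-1/2}).
\end{equation*}
Since $\int\varrho=1+O(\ep)$ and $\int\sqrt x\,|\varrho|\le C\sqrt\ep$, the conclusion follows from the last inequality in \eqref{f1}.
\end{proof}

Next we remove neighbourhoods of the wall $x=M$ and of the point $x=N$. Let $\chi_0$ be a smooth function, independent of $s$, with $0\le\chi_0\le1$, $|\chi_0'|\le C/d$, and $|\chi_0''|\le C/d^2$. We require $\chi_0=0$ where $\operatorname{dist}(x,\{M,N\})\le d$, and $\chi_0=1$ where this distance is at least $2d$. We set
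\begin{equation*}
\varphi_0:=\frac1{1-x/N},\qquad\varphi:=\chi_0\varphi_0,\qquad f_0:=(x+2a)\varphi.
\end{equation*}
By \eqref{ident} we have $\LL f_0=i-(1-s)\varrho-h$, where
\begin{equation*}
h:=i(1-\chi_0)+(1-s)\varrho(\varphi-1)+\frac{2ia}N\varphi+\frac x{x+a}\varphi'+\Big(\frac{x(x+2a)}{x+a}\varphi'\Big)'.
\end{equation*}

\begin{lemma}\label{lem-f0}
We have $\|h\|_*<\infty$ and
\begin{equation}\label{cross}
\Big|\int f_1h\Big|\le C\ep\sqrt{\log L}.
\end{equation}
Moreover, there is $J\in[\log L,\frac43\log L]$, independent of $s$, such that
\begin{equation}\label{J}
\int\frac{f_0}{(x+a)^2}=J+O(\ell).
\end{equation}
\end{lemma}

\begin{proof}
The proof has three steps.

\smallskip
\textit{Step 1. Bounds for $h$.} Since $\varphi-1=\chi_0-1+x\varphi/N$ and $x|\varrho|\le C$, we have
\begin{equation*}
|h|\le C\big(1-\chi_0+|\varphi|/N+|\varphi'|+x|\varphi''|\big).
\end{equation*}
On $(0,L/2)$ this gives $|h|\le C/L$.

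Now let $x\in(L/2,M)$ and $r(x):=d+\operatorname{dist}(x,\{M,N\})$. We have $\varphi_0=1/(xQ_0)$ and $\varphi_0^{(j)}=j!\,\varphi_0/(N-x)^j$. Therefore \eqref{away} gives
\begin{equation}\label{phi}
|\varphi^{(j)}|\le\frac{Cd^2}{x\,r^j}\quad\text{on }(L/2,M),\qquad j=0,1,2.
\end{equation}
In addition, $|\varphi|/N\le2/r$ and $1-\chi_0\le3d/r$. Hence $|h|\le Cd/r$, and
\begin{equation}\label{hfar}
\int_{L/2}^M\frac{|h|^2}\omega\le Cd^4\int_{L/2}^M\frac1{r^2}\le Cd^3=CL^2.
\end{equation}

\smallskip
\textit{Step 2. Proof of \eqref{cross}.} Let $\theta:=\max\{1,\min\{x,L\}/x_0\}^2$. By Step 1 and \eqref{om},
\begin{equation*}
\|h/\theta\|_*^2\le\frac C{L^2}\int_0^{L/2}\frac{x_\ep}{\theta^2}+\frac C{L^2}\le\frac C{L^2}.
\end{equation*}
If $N\ge2L$, then $M=L$ and $\omega\ge1/(2L)$ on $(0,M)$. If $N<2L$, then $\omega\ge(|N-x|+d)/(8L^2)$ on $(1,4L)$ and $\omega\ge1/(4L)$ on $(4L,\infty)$. In both cases
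\begin{equation*}
\|\theta\varrho\|_*^2\le C+C\ep^2\int_1^M\frac{\min\{1,L^4x^{-4}\}}\omega\le C\ep^2L^2\log L,
\end{equation*}
where we used $\ep L\ge1$. By Lemma \ref{lem-key} we have $\|\theta f_1\|_E\le C\ep L\sqrt{\log L}$, and \eqref{cross} follows from the Cauchy--Schwarz Inequality.

\smallskip
\textit{Step 3. Proof of \eqref{J}.} The interval $(0,1)$ contributes $O(\ell)$. For $x\ge1$ we have $|\varphi|\le Cx$ and
\begin{equation*}
\frac{x+2a}{(x+a)^2}=\frac1x-\frac{a^2}{x(x+a)^2}.
\end{equation*}
Thus it is enough to evaluate the real number $\int_1^M\varphi/x$, which does not depend on $s$.

By \eqref{phi} we have $|\varphi|/x\le C/d$ on $(L/2,M)$. Hence a subinterval of $(L/2,M)$ of length at most $6d$ contributes $O(1)$. Where $\chi_0=1$, a primitive of $\varphi/x$ is $-\log|Q_0|$. If $M<N+4d$, we set $x_1:=L-2d$. Otherwise $N=L$; we then set $x_1:=M-2d$, and note that $|Q_0(N-2d)|/|Q_0(N+2d)|=1+o(1)$. In both cases
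\begin{equation*}
\int_1^M\frac\varphi x=-\log|Q_0(x_1)|+O(1),\qquad cL^{-4/3}\le|Q_0(x_1)|\le\frac2L,
\end{equation*}
where $Q_0(\infty):=-1/N$. This proves \eqref{J}.
\end{proof}

Let $f_2\in E$ be the solution of $\LL f_2=h$. We define
\begin{equation*}
f^s:=f_0+(1-s)f_1+f_2,\qquad\DD(s):=\int\frac{f^s}{(x+a)^2}.
\end{equation*}
Then $\LL f^s=i$, and $\DD$ is holomorphic by Remark \ref{rem-ex}.

\subsection{The eigenvalue}
\begin{lemma}\label{lem-ker}
The operator defined by $\BB^0_s$ on $V_M$ is injective if and only if $\DD(s)\ne0$.
\end{lemma}

\begin{proof}
Let $\xi$ belong to the kernel, and let $f:=(x+a)^2\xi'$. Every function of $C_c^\infty(0,M)$ with mean zero is the derivative of a test function. Hence \eqref{subst} gives $\LL f=i\nu$ for a constant $\nu$. By Remark \ref{rem-axis} we have $f\in H^1(0,1)$.

Let $\theta:=\min\{1,x_0/x\}$. Then $\theta f\in E$, because $\xi\in V_M$. Also $\theta f^s\in E$, because $f_0$ and $f_0'$ are bounded, and $f_0$ vanishes near $M$ if $M<\infty$. Lemma \ref{lem-key} gives $f=\nu f^s$. Therefore $0=\int\xi'=\nu\DD(s)$, and $\DD(s)\neq0$ implies $\xi=0$.

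Conversely, assume $\DD(s)=0$. Then the function defined by $\xi(0)=0$ and $\xi'=f^s/(x+a)^2$ on $(0,M)$ is a nonzero element of $V_M$. By \eqref{volt} we have $x(S\xi)''=O(x)$ near $0$. If $\phi\in V_M$ has compact support in $[0,M)$, then $x\phi'(x)\to0$ along a sequence $x\to0^+$. An integration by parts and \eqref{subst} give
\begin{equation*}
\BB^0_s(\xi,\phi)=\int\overline{\phi'}=0.
\end{equation*}
By Remark \ref{rem-V}, $\xi$ belongs to the kernel.
\end{proof}

\begin{lemma}\label{lem-asym}
We have
\begin{equation}\label{asym}
\DD(s)=J-\frac{1+O(\ell^{-1/2})}{s\,\ell}+O\big(\ell+\sqrt{\log L}\big).
\end{equation}
\end{lemma}

\begin{proof}
The bilinear form associated with $\LL$ is symmetric on $E$, so $\int\varrho f_2=\int f_1h$. Hence
\begin{equation*}
\DD(s)=\int\frac{f_0}{(x+a)^2}+\frac{1-s}a\int\varrho f_1+\frac1a\int f_1h.
\end{equation*}
Since $ia=-s$, the formula follows from Lemmas \ref{lem-f1} and \ref{lem-f0}.
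\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-root}]
Write $s=s_L\zeta$ and $j:=J/\log L\in[1,\frac43]$. Since $\ell/\log\log L\to1$, formula \eqref{asym} gives
\begin{equation*}
\frac{\DD(s_L\zeta)}{\log L}=j-\frac1\zeta+o(1)\quad\text{as }L\to\infty,
\end{equation*}
uniformly for $|\zeta-1|\le\frac13$ and for all admissible pairs. The function $j-1/\zeta$ vanishes at $\zeta=1/j\in[\frac34,1]$, and its modulus is at least $\frac1{16}$ on the circle $|\zeta-1|=\frac13$. By the Rouch\'e Theorem, for large $L$ the function $\DD$ has a zero in the interior of $\Sigma$ and no zero on $\partial\Sigma$. It remains to apply Lemma \ref{lem-ker}.
\end{proof}

\section{The linear instability}\label{sec-lin}

From now on $L$ is a fixed number for which Proposition \ref{prop-root} holds.

\begin{proposition}\label{prop-pers}
There is $\delta_0>0$ with the following property. If $0<\delta,\kappa\le\delta_0$ and $(M,N)$ is admissible, with $M<\infty$, then $\BB_s$ is not injective for some $s\in\Sigma$.
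\end{proposition}

\begin{proof}
Suppose not. Then there are parameters $(\delta_j,\kappa_j,M_j,N_j)$, with $\delta_j,\kappa_j\to0$, whose operators $\BB^{(j)}_s$ are injective for every $s\in\Sigma$. By Lemma \ref{lem-gard} they are invertible for large $j$. Passing to a subsequence, we may assume that $(M_j,N_j)$ converges in $[L,\infty]^2$ to an admissible pair $(M,N)$. Let $\BB^0_s$ be the limit form of this pair, and let $\mu_j:=\kappa_j^2/(4N_j)$.

We shall use the following observation. Let $s_j\to s$ in $\Sigma$, and let $\xi_j\in V_{M_j}$ satisfy $\|\xi_j\|_{\mu_j}\le C$. Then a subsequence of $\xi_j$ converges weakly in $V_\infty$ to some $\xi\in V_M$. If $\phi\in V_M$ has compact support in $[0,M)$, then $\phi\in V_{M_j}$ for large $j$, and
\begin{equation*}
\mu_j\int_0^\infty x|\xi_j||\phi|\de x\le C_\phi\sqrt{\mu_j}\to0.
\end{equation*}
Hence, by Lemma \ref{lem-dec},
\begin{equation}\label{conv}
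\BB^{(j)}_{s_j}(\xi_j,\phi)\to\BB^0_s(\xi,\phi),\qquad\BB^{(j)}_{s_j}(\phi,\xi_j)\to\BB^0_s(\phi,\xi).
\end{equation}

\smallskip
\textit{Step 1. The inverses are uniformly bounded on $\partial\Sigma$}, in the norms $\|\cdot\|_{\mu_j}$. Otherwise, along a subsequence, there are $s_j\to s\in\partial\Sigma$ and $\xi_j\in V_{M_j}$ such that
\begin{equation*}
\|\xi_j\|_{\mu_j}=1,\qquad\|\BB^{(j)}_{s_j}\xi_j\|^*_{\mu_j}\to0.
\end{equation*}
By \eqref{gard} and Remark \ref{rem-V}, the weak limit $\xi$ is not zero. By \eqref{conv} and density, it belongs to the kernel of $\BB^0_s$. This contradicts Proposition \ref{prop-root}.

\smallskip
\textit{Step 2. Conclusion.} Let $s_0$ be given by Proposition \ref{prop-root}, and let $\xi_0\ne0$ belong to the kernel of $\BB^0_{s_0}$. The inverses of $\BB^{(j)}_s$ are holomorphic near $\Sigma$. By Step 1 and the Maximum Principle they are uniformly bounded at $s_0$, and so are their adjoints. Hence there are $\phi_j\in V_{M_j}$, with $\|\phi_j\|_{\mu_j}\le C$, such that
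\begin{equation*}
\BB^{(j)}_{s_0}(\xi,\phi_j)=(\xi,\xi_0)_V\quad\text{for every }\xi\in V_{M_j}.
\end{equation*}
By \eqref{conv} and density, a weak limit $\phi\in V_M$ satisfies $\BB^0_{s_0}(\xi,\phi)=(\xi,\xi_0)_V$ for every $\xi\in V_M$. Taking $\xi=\xi_0$ we get $\xi_0=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-lin}]
We may assume $\delta_0\le s_L/3$. We set
\begin{equation*}
\beta_0:=\frac2{2+\delta_0},\qquad K:=\frac{\sqrt L}{\delta_0},\qquad c_0:=\frac{s_L}{12}.
\end{equation*}
Assume \eqref{cond}, and define $k$ by \eqref{klambda}. Then $\delta\le\delta_0$ and $\delta W=2\Theta/\beta\in[2\Theta,4\Theta]$. By \eqref{par},
\begin{equation*}
M=L\max\Big\{1,\frac R{8\Theta}\Big\},\qquad N=L\max\Big\{\frac{8\Theta}R,1\Big\},
\end{equation*}
so $(M,N)$ is admissible. Since $\Theta\ge K$ and $\Theta^3\ge K^3R$, we have
\begin{equation*}
\kappa^2=\frac M{(\delta W)^2}\le L\max\Big\{\frac1{\Theta^2},\frac R{\Theta^3}\Big\}\le\frac L{K^2}=\delta_0^2.
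\end{equation*}
Let $s\in\Sigma$ be given by Proposition \ref{prop-pers}. Then $\Re(s-\delta)\ge s_L/3$ and $|s-\delta|\le2s_L$. Lemma \ref{lem-mode} provides the growing mode, and the bounds on $\lambda$ follow from \eqref{par}.
\end{proof}

\section{The nonlinear instability}\label{sec-nl}

In this section the constants may depend on $R$, $W$, and $\beta$, and the norms are taken on $\Pi_k$.

\begin{lemma}\label{lem-en}
There is $\Gamma>0$ with the following property. Let $(u,p,\sigma)$ be a strong solution with $|\sigma-\sigma_*|\le1$. Let $(\tilde u,\tilde p,\tilde\sigma)$ be smooth, with $\tilde p-p_*$ periodic, $\div\tilde u=0$, and $\tilde u=0$ on the wall. Assume that it solves \eqref{mom}--\eqref{const} up to a residual $r$, and that $\|\tilde u(t)-u_*\|_{C^1}+\|\tilde\sigma(t)-\sigma_*\|_{C^1}\le1$. Then the function $Y:=R\|u-\tilde u\|^2+\|\sigma-\tilde\sigma\|^2$ satisfies
\begin{equation*}
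\dot Y\le\Gamma\big(Y+\|r\|^2\big).
\end{equation*}
Moreover, every growing mode with wave number in $k\mathbb Z$ satisfies $\Re\lambda\le\Gamma$.
\end{lemma}

\begin{proof}
Let $v:=u-\tilde u$ and $\tau:=\sigma-\tilde\sigma$. We subtract the two systems, writing
\begin{equation*}
(u\cdot\nabla)\sigma-(\tilde u\cdot\nabla)\tilde\sigma=(u\cdot\nabla)\tau+(v\cdot\nabla)\tilde\sigma,\qquad(\nabla u)\sigma-(\nabla\tilde u)\tilde\sigma=(\nabla v)\sigma+(\nabla\tilde u)\tau,
\end{equation*}
and similarly for the other quadratic terms. Testing with $v$ and $\tau$, and using the Poincar\'e Inequality, we get
\begin{gather*}
\frac R2\frac{\mathrm d}{\mathrm dt}\|v\|^2+\beta\|\nabla v\|^2\le CR\|v\|^2+C(\|\tau\|+\|r\|)\|\nabla v\|,\\
\frac12\frac{\mathrm d}{\mathrm dt}\|\tau\|^2\le C(\|\nabla v\|+\|\tau\|+\|r\|)\|\tau\|.
\end{gather*}
The first assertion follows from Young's inequality. The same computation applies to \eqref{lin} and, together with Proposition \ref{prop-fred}(c), gives the second one.
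\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-nonlin}]
Let $\Lambda$ be the supremum of $\Re\lambda$ over all growing modes with wave number in $k\mathbb Z$. By Theorem \ref{thm-lin} and Lemma \ref{lem-en} we have $0<\Lambda\le\Gamma$. We choose such a mode $Z_{10}=(u_1,p_1,\tau_1)$, with parameters $(k_1,\lambda)$ and $\alpha:=\Re\lambda>\Lambda/2$. By Proposition \ref{prop-fred}(c) we can normalize it so that $\|2\Re(\e^{ik_1z}\tau_1)\|=1$.

Fix an integer $n\ge1$ with $2(n+1)\alpha>\Gamma$, and let $Z_{01}:=\overline{Z_{10}}$. For $0<\nu\le1$ and $t\le0$ we set
\begin{equation*}
(\tilde u,\tilde p,\tilde\sigma):=(u_*,p_*,\sigma_*)+\sum_{\substack{j,l\ge0\\1\le j+l\le n}}\nu^{j+l}\,\e^{(j\lambda+l\overline\lambda)t+i(j-l)k_1z}Z_{jl}(y).
\end{equation*}
We insert this sum in \eqref{mom}--\eqref{const} and collect the terms with the same indices. For $j+l\ge2$ we obtain for $Z_{jl}$ the system \eqref{stress}--\eqref{bc} with parameters $((j-l)k_1,j\lambda+l\overline\lambda)$, and with smooth sources determined by the terms of lower order. Since $(j+l)\alpha>\Lambda$, Proposition \ref{prop-fred} gives a smooth solution. By uniqueness we can take $Z_{lj}=\overline{Z_{jl}}$, so the sum is real. Its residual satisfies
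\begin{equation*}
\|r(t)\|\le C(\nu\e^{\alpha t})^{n+1}.
\end{equation*}

If $\nu$ is small, then for all $t\le0$ the matrix $\tilde\sigma$ is positive definite and $(\tilde u,\tilde\sigma)$ satisfies the bound required in Lemma \ref{lem-en}. Given $T>0$, we set $(u^0,\sigma^0):=(\tilde u(-T),\tilde\sigma(-T))$. This datum has the required smallness.

After a translation in time, let $(u,p,\sigma)$ be a strong solution on $[-T,0]$ with this datum and with $|\sigma-\sigma_*|\le1$. By Lemma \ref{lem-en},
\begin{equation*}
\|\sigma(0)-\tilde\sigma(0)\|^2\le C\nu^{2n+2}\int_{-\infty}^0\e^{(2(n+1)\alpha-\Gamma)t}\de t\le C\nu^{2n+2}.
\end{equation*}
Hence $\|\sigma(0)-\sigma_*\|\ge\nu-C\nu^2$, with $C$ independent of $T$ and $\nu$. We fix $\nu$ so small that this lower bound is at least $\nu/2$. Since $\sigma$ is continuous in time with values in $L^2$, the theorem holds with $\eta:=\min\{1,\nu/(4|\Pi_k|^{1/2})\}$.
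\end{proof}

\appendix
\section{}

\begin{proof}[Proof of Proposition \ref{prop-fred}]
We denote by $\mathcal O_j$ any linear differential operator of order at most $j$ with coefficients in $C^\infty(\overline\Omega)$, and we omit the sources. Since $\Re G>0$, system \eqref{stress} gives
\begin{gather*}
\tau_{\perp\perp}=G^{-1}(\nabla u_\perp+\nabla u_\perp^T)+\mathcal O_0u,\qquad\tau_{\perp3}=G^{-1}\nabla u_3+\mathcal O_1u_\perp+\mathcal O_0u,\qquad\tau_{33}=\mathcal O_1u.
\end{gather*}
The function $\beta_1:=\beta+\frac{1-\beta}{WG}$ satisfies $\Re\beta_1\ge\beta$. We substitute these expressions in \eqref{vel}, use $\nabla\div u_\perp=-ik\nabla u_3$, divide by $\beta_1$, and set $q:=p/\beta_1$. We obtain the equivalent system
\begin{equation}\label{tri}
\begin{cases}
-\Delta u_\perp+\nabla q=\mathcal O_1u+\mathcal O_0q,\\
\div u_\perp=-iku_3,\\
-\Delta u_3+\mathcal O_2u_\perp=\mathcal O_1u+\mathcal O_0q.
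\end{cases}
\end{equation}

We use two classical facts about the Stokes operator $(u_\perp,q)\mapsto(-\Delta u_\perp+\nabla q,\div u_\perp)$ on the disc (see \cite[Chapter I]{Te}). As a map from $H^1_0\times L^2$ to $H^{-1}\times L^2$, it has kernel and cokernel of dimension one. Moreover, for $m\ge1$, data in $H^{m-1}\times H^m$ give solutions in $H^{m+1}\times H^m$.

(a) Suppose that $u\in H^m$ and $q\in H^{m-1}$. The first two equations of \eqref{tri} give $u_\perp\in H^{m+1}$ and $q\in H^m$. The third one then gives $u_3\in H^{m+1}$. We conclude by induction.

(b) The left-hand side of \eqref{tri} defines a triangular operator from $H^1_0\times L^2\times H^1_0$ to $H^{-1}\times L^2\times H^{-1}$, which is Fredholm of index zero. The right-hand side is a compact perturbation. Suppose that there is no growing mode. If $k\ne0$, then the kernel is trivial by (a), and the system is solvable. If $k=0$, the kernel consists of the constant pressures $p$. The range then has codimension one, so it consists of all data whose second component has mean zero. Our data are of this type.

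(c) Let $\tau=0$, and let $e\in\R^2$. The first equation of \eqref{stress} gives
\begin{equation*}
(e\cdot\nabla)(u_\perp\cdot e)+ikW(g\cdot e)(u_\perp\cdot e)=0.
\end{equation*}
Integrating along lines from $\partial\Omega$, we get $u_\perp=0$. The second equation becomes $\nabla u_3+ikWu_3g=0$, and in the same way $u_3=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CS}{\sc H.A. Castillo S\'anchez, M.R. Jovanovi\'c, S. Kumar, A. Morozov, V. Shankar, G. Subramanian, H.J. Wilson}: Understanding viscoelastic flow instabilities: Oldroyd-B and beyond, {\it J. Non-Newtonian Fluid Mech.} {\bf 302} (2022), 104742.

\bibitem{Ch}{\sc I. Chaudhary, P. Garg, G. Subramanian, V. Shankar}: Linear instability of viscoelastic pipe flow, {\it J. Fluid Mech.} {\bf 908} (2021), A11.

\bibitem{CWZ}{\sc Q. Chen, D. Wei, Z. Zhang}: Linear stability of pipe Poiseuille flow at high Reynolds number regime, {\it Comm. Pure Appl. Math.} {\bf 76} (2023), 1868--1964.

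\bibitem{DMS}{\sc G. Dal Maso, F. Sapio}: Quasistatic limit of a dynamic viscoelastic model with memory, arXiv preprint, 2021.

\bibitem{DZ}{\sc M. Dong, M. Zhang}: Asymptotic study of linear instability in a viscoelastic pipe flow, {\it J. Fluid Mech.} {\bf 935} (2022), A28.

\bibitem{Ga}{\sc P. Garg, I. Chaudhary, M. Khalid, V. Shankar, G. Subramanian}: Viscoelastic pipe flow is linearly unstable, {\it Phys. Rev. Lett.} {\bf 121} (2018), 024502.

\bibitem{Gr}{\sc E. Grenier}: On the nonlinear instability of Euler and Prandtl equations, {\it Comm. Pure Appl. Math.} {\bf 53} (2000), 1067--1091.

\bibitem{KP}{\sc R.R. Kerswell, J. Page}: Asymptotics of the centre-mode instability in viscoelastic channel flow: with and without inertia, {\it J. Fluid Mech.} {\bf 991} (2024), A13.

\bibitem{KSS}{\sc M. Khalid, V. Shankar, G. Subramanian}: Continuous pathway between the elasto-inertial and elastic turbulent states in viscoelastic channel flow, {\it Phys. Rev. Lett.} {\bf 127} (2021), 134502.

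\bibitem{MS}{\sc A.N. Morozov, W. van Saarloos}: An introductory essay on subcritical instabilities and the transition to turbulence in visco-elastic parallel shear flows, {\it Phys. Rep.} {\bf 447} (2007), 112--143.

\bibitem{Ol}{\sc J.G. Oldroyd}: On the formulation of rheological equations of state, {\it Proc. Roy. Soc. London Ser. A} {\bf 200} (1950), 523--541.

\bibitem{RH}{\sc J.M. Rallison, E.J. Hinch}: Instability of a high-speed submerged elastic jet, {\it J. Fluid Mech.} {\bf 288} (1995), 311--324.

\bibitem{Te}{\sc R. Temam}: Navier--Stokes Equations. Theory and Numerical Analysis. North-Holland, Amsterdam, 1979.

\end{thebibliography}
\end{document}
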